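# Kemer theory for arbitrary Hopf actions: finite bases, integer exponents, and the failure of representability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let H be a finite-dimensional Hopf algebra in characteristic zero. We prove that every H-module algebra satisfying an ordinary polynomial identity has a finite basis of H-identities and an integer H-PI-exponent. Versions of both results hold for every Hopf algebra acting through a finite-dimensional algebra of operators; in particular we prove the Amitsur–Bahturin conjecture for associative algebras. In contrast, Kemer's representability theorem holds for H if and only if H is semisimple. Our proof of the finite basis property therefore takes a different route from Kemer's.

## 1. Results

Throughout, k is a field of characteristic zero and H is a Hopf algebra over k. An *H-algebra* is an associative, not necessarily unital, left H-module algebra. It is *PI* if it satisfies a nonzero ordinary identity. The action on W is *finite* if the image of H in End_k(W) is finite-dimensional. This is automatic if H or W is finite-dimensional.

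Let F(X) = T⁺(H ⊗ kX) be the free H-algebra on X. For countable X, a *T-space* is a subspace of F(X) stable under all H-algebra endomorphisms. A *T-ideal* is a T-space that is also an H-stable ideal. Write Id(W) for the T-ideal of H-identities of W. Let P_n be the space of multilinear H-polynomials in x_1,…,x_n, and put

$$c_n^H(W)=\dim P_n/(P_n\cap \operatorname{Id}(W)).$$

**Previous results.** For H = k, Kemer [Ke] proved that every PI algebra has the identities of the Grassmann envelope of a finite-dimensional superalgebra. From this *representability theorem* he solved Specht's problem: Id(W) is finitely generated. Shchigolev [Sh] extended finite generation to ordinary T-spaces. Giambruno and Zaicev [GZ] proved that lim c_n^{1/n} exists and is an integer.

For PI algebras graded by a finite group, representability and finite generation are due to Aljadeff and Kanel-Belov [AB], and independently to Sviridova [Sv] for abelian groups. The exponent theorem was completed in [AG]. Karasik [Ka] proved all three theorems for finite-dimensional *semisimple* H.

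For arbitrary H, the Amitsur–Bahturin conjecture asserts that every finite-dimensional H-algebra has an integer exponent (see [Go, §1]). Gordienko proved it when the Jacobson radical is H-stable, and when H is built from a semisimple Hopf algebra by Ore extensions by skew-primitive elements. He reduced the general case to a property of H-simple algebras [Go].

We remove semisimplicity.

**Theorem A (Specht property).** *Let W be a PI H-algebra with finite action. The T-spaces containing Id(W) satisfy the ascending chain condition. The T-ideal Id(W) is generated by finitely many polynomials together with the linear identities hx, h ∈ Ann_H W. In particular, if dim H < ∞, every PI H-algebra has a finite basis of H-identities.*

**Theorem B (representability).** *For finite-dimensional H, the following are equivalent.*

1. *H is semisimple.*
2. *Every PI H-algebra has the H-identities of the Grassmann envelope of an H-module superalgebra that is finite-dimensional over an extension field of k.*

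*For every nonsemisimple H there is a counterexample to (2) generated by one element as an H-algebra.*

The implication (1) ⇒ (2) is Karasik's theorem. The converse is new.

**Theorem C (exponent).** *Let W be a nonnilpotent PI H-algebra with finite action. There are an integer d ≥ 1 and a constant r such that*

$$n^{-r}d^n\le c_n^H(W)\le n^r d^n\qquad(n\gg0).$$

*In particular, the Amitsur–Bahturin conjecture holds for associative algebras.*

As in [AB] and [Ka], we assume an ordinary identity. We do not address the finite basis problem without that assumption.

**Methods and credit.** For Theorem A we mark letters in a polynomial, use multiplication at the marks to apply a Hilbert basis argument, and erase the marks by Euler's formula. Substitutions of the form x ↦ x + ax, combined with Artin–Rees arguments, go back to work of Grishin, Belov and Shchigolev on T-spaces; see also [FKK]. The marking construction is related to the covers of Billig and Futorny [BF].

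Theorem B encodes a definite integral in a T-ideal. Theorem C combines the Razmyslov–Zubrilin method, as in [AB, §10], and a version of Gordienko's reduction with a new semistability property of H-simple algebras.

## 2. Tools and reductions

We use the following known results. For (T1)–(T3) see [AGPR] and [MR, Chapter 13].

**(T1)** The ordinary codimensions of a PI algebra are exponentially bounded (Regev). An affine PI algebra is spanned by products of boundedly many powers of elements from a finite set of words in its generators (Shirshov). In particular it has polynomial growth.

**(T2)** An affine PI algebra has a homomorphism with nilpotent kernel to a matrix algebra over an extension field (Razmyslov–Kemer–Braun and Posner).

**(T3)** Given finitely many matrices over a commutative k-algebra, the k-algebra C generated by the traces of their products is affine. The C-algebra generated by the matrices is a finite C-module. If R is a unital affine prime PI algebra, the k-algebra Z generated by its reduced traces is affine, ZR is finite over Z, and R contains a nonzero ideal of Z (Procesi, Razmyslov, Schelter).

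**(T4)** If I is an ideal of the unital free algebra T = T(V), the homomorphism

$$T\to\begin{pmatrix}T/I&T/I\otimes V\otimes T/I\\0&T/I\end{pmatrix},\qquad v\mapsto\begin{pmatrix}v&1\otimes v\otimes1\\0&v\end{pmatrix}$$

has kernel I² (Lewin [Le]).

**(T5)** A finite-dimensional H-algebra without nonzero nilpotent H-stable ideals is a product of unital H-simple algebras (Skryabin and Van Oystaeyen; see [Go, §2.3], which includes the nonunital case).

**(T6)** Let B be a finite-dimensional H-simple algebra and M a finite-dimensional H-equivariant right B-module. Then M^{⊕t} is free for some t ≥ 1 (Skryabin [Sk1, §7]; see also [Sk2, Lemma 3.1]).

We also use that, in characteristic zero, derivations of a Noetherian algebra preserve its minimal primes.

**Lemma 2.1.** *Let Y be finite, and let Γ be an H-stable ideal of F(Y) such that R = F(Y)/Γ is PI with finite action. There is an H-algebra A with finite action, free of finite rank over a commutative k-algebra K, and a homomorphism F(Y) → A with kernel contained in Γ. The action on A is K-linear.*

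*Proof.* Put H̄ = H/Ann R and F̄ = T⁺(H̄ ⊗ kY). This is an affine H-algebra mapping onto R. Choose ρ: R → M_n(K) as in (T2). The map r ↦ (h ↦ ρ(hr)) is an H-algebra homomorphism to the convolution algebra Hom(H, M_n(K)), where (gφ)(h) = φ(hg).

The K-span of its image lies in Hom(H̄, M_n(K)), so it is finite-dimensional and has finite action. We obtain a map F̄ → A whose kernel I has nilpotent image in R.

Put A¹ = K ⊕ A. By (T4), I² is the kernel of an H-algebra map from F̄ to

$$\begin{pmatrix}A\otimes_kK&A^1\otimes_k(\bar H\otimes kY)\otimes_kA^1\\0&K\otimes_kA\end{pmatrix}.$$

This algebra has finite action and is free of finite rank over K ⊗_k K. Iterate until the kernel maps to zero in R. ∎

Next is the usual passage to affine superalgebras [Ke, BB]. Put H₂ = H ⊗ k[ℤ/2]. For the super vector space V = k^{m|m}, the algebra

$$F_V=T^+(H\otimes V)=\bigoplus_n P_n\otimes_{S_n}V^{\otimes n}$$

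is the free H₂-algebra on m generators. Here S_n acts on V^{⊗n} by the sign rule. For a T-space N put

$$N_V=\bigoplus_n (N\cap P_n)\otimes_{S_n}V^{\otimes n}.$$

Since N is closed under substitutions, N_V is also the span of all sign-rule evaluations of multilinear elements of N at homogeneous elements of F_V. Thus N_V is stable under H₂-endomorphisms. It is an H₂-stable ideal if N is a T-ideal.

**Lemma 2.2.** *Let W be PI with finite action and Γ = Id(W). For large m:*

1. *N ↦ N_V preserves strict inclusions between T-spaces containing Γ.*
2. *R = F_V/Γ_V is an affine PI H₂-algebra with finite action.*
3. *A multilinear polynomial lies in Γ if and only if all its sign-rule evaluations on R vanish.*

*Proof.* Finiteness of the action and (T1) give c_n^H(W) ≤ bⁿ for some b ≥ 1. Choose m so that the Specht module of the square (m^m) has dimension greater than b^{2m²+1}.

The corresponding central idempotent, acting on m² of the variables, kills P_n/(P_n ∩ Γ) for m² ≤ n ≤ 2m² + 1. Substituting words into the gaps between these variables shows that it does so for all n ≥ m². Hence no constituent S^λ of P_n/(P_n ∩ Γ) contains that square.

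By [BR], S^λ ⊗_{S_n} V^{⊗n} ≠ 0 whenever λ_{m+1} ≤ m. This gives (1) and (3). The ideal Ann_H W kills R, so R has finite action and is affine. Its even part satisfies the ordinary identities of W. A superalgebra with PI even part is PI [BC], giving (2). ∎

## 3. The ascending chain condition

Fix F = F(x_1,…,x_m) and F¹ = k ⊕ F. For a ∈ F¹, let D_a be the H-linear derivation of F with

$$D_a(x_j)=ax_j\qquad(1\le j\le m).$$

Thus D_1 is the degree operator. Call a subspace *stable* if every D_a preserves it. Stable subspaces are graded.

**Theorem 3.1.** *Let Γ be an H-stable ideal such that F/Γ is PI with finite action. The stable subspaces of F containing Γ satisfy the ascending chain condition.*

This implies Theorem A. A subspace preserved by the endomorphisms x_j ↦ x_j + θax_j, θ ∈ k, is preserved by D_a. So Lemma 2.2 and Theorem 3.1 for H₂ give the chain condition on T-spaces. For finite generation, apply that chain condition to the relatively free algebra defined by one ordinary identity of W and the identities hx, h ∈ Ann_H W.

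### 3.1. A Hilbert basis lemma

A *D-space* is a nonnegatively graded vector space with operators D_a, a ∈ F¹. We require that D_a be linear in a, that D_a have degree deg a for homogeneous a, and that D_1 be the degree operator. For D-algebras and their D-modules we also require the Leibniz rule.

Let Ω be a set of operators on a D-space M. Call M *Ω-Noetherian* if, for every affine commutative k-algebra B, the stable Ω-invariant B-submodules of B ⊗ M satisfy the ascending chain condition. All operators act on the second factor. When Ω is empty, call M *strongly Noetherian*. These properties pass to subquotients and extensions compatible with the operators.

**Lemma 3.2.** *Let Z be an affine commutative D-algebra with Z_0 = k. Let L be a D-module over Z, not necessarily finitely generated, and let 𝔠 ⊂ Z_+ be a stable ideal. If every L/𝔠ⁿL is strongly Noetherian, then L is 𝔠-Noetherian.*

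*Proof.* We first prove:

(∗) If L/Z_+L is strongly Noetherian, then L is Z-Noetherian.

Filter L by Z_{≥j}L. This filtration is finite in each degree. If a is homogeneous of positive degree, then D_aZ_j ⊂ Z_{>j}, so D_a acts Z-linearly on gr L. There is a natural surjection

$$Z\otimes(L/Z_+L)\to\operatorname{gr}L.$$

Let N be a stable (B ⊗ Z)-submodule of B ⊗ L. Then gr N is homogeneous for both the degree and the filtration index, hence also for their difference. Its preimage in (B ⊗ Z) ⊗ (L/Z_+L) is therefore stable under every D_a acting on the last factor, including D_1. The hypothesis, with coefficient ring B ⊗ Z, makes chains of these preimages stabilize. This proves (∗).

Our assumption makes L/Z_+L strongly Noetherian. Thus (∗) applies to (Z, L). It also applies to the Rees algebra ⊕𝔠ⁿ and its module ⊕𝔠ⁿL, graded by the degree inherited from Z and L: the quotient by the augmentation ideal is again L/Z_+L.

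Let N_1 ⊂ N_2 ⊂ ⋯ be stable 𝔠-invariant B-submodules of L_B = B ⊗ L. By (∗), ZN_i equals a fixed module N̄ for i ≥ i_0.

Consider the Rees submodule ⊕(N̄ ∩ 𝔠ⁿL_B). Its first j components generate a stable submodule for each j. By (∗), finitely many components generate all of it. Consequently, for some n,

$$\bar N\cap\mathfrak c^nL_B\subset\mathfrak c\bar N=\mathfrak cN_{i_0}\subset N_{i_0}.$$

So the intersections N_i ∩ 𝔠ⁿL_B stabilize. The images of the N_i modulo 𝔠ⁿL_B stabilize by hypothesis. Hence the N_i stabilize. ∎

### 3.2. Modules over a trace ring

Take A and K from Lemma 2.1. Let O be the polynomial ring over K in the coordinates of m elements of A. Let π: F → A ⊗_K O be evaluation at the generic elements. Then ker π ⊂ Γ.

Let τ be the trace of left multiplication on A¹ ⊗_K O, and put

$$C=k[\tau\pi(F)],\qquad \mathcal A=C\pi(F),\qquad \mathcal A^1=C\oplus\mathcal A.$$

Since the action is finite, π(F) is affine. By (T3), C is affine and 𝒜¹ is a finite C-module. Also C_0 = k, and H acts C-linearly.

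Define a K-linear derivation D_a of O by sending the coordinates of π(x_j) to those of π(ax_j). Its extension to A ⊗_K O commutes with H and τ and satisfies D_aπ = πD_a. Thus C and 𝒜¹ are D-algebras. We suppress π from now on.

Let T_r be the r-th tensor power of 𝒜¹ over C, for r ≥ 1. Let 𝒞 be the class of subquotients, by stable C-submodules, of finite direct sums of the T_r. Since π(F) ⊂ T_1, Theorem 3.1 follows from the next statement.

**Proposition 3.3.** *Every module in 𝒞 is strongly Noetherian.*

*Proof.* We use Noetherian induction on the support in Spec C.

The annihilator of a module in 𝒞 is stable, and so are the primes minimal over it. Filtering by products of these primes reduces us to a module with support V(𝔭) that is killed by the stable prime 𝔭. We may assume:

(IH) If Q ∈ 𝒞 is supported in V(𝔭) and Q_𝔭 = 0, then Q is strongly Noetherian.

By the ordinary Artin–Rees lemma, our module is a subquotient of a finite sum of modules T_r/𝔭ⁿT_r. So it suffices to treat

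$$M=T_r/\mathfrak p^nT_r.$$

Put Λ = C/𝔭ⁿ, S = 𝒜/𝔭ⁿ𝒜 and S¹ = Λ ⊕ S. The trace induces a Λ-linear map τ: S → Λ.

**Step 1: marked expressions.** The module M is spanned by expressions

$$\tau(w_1)\cdots\tau(w_s)\;v_1\otimes\cdots\otimes v_r,\tag{1}$$

where the w_i are nonempty words and the v_i are possibly empty words in the letters hx_j.

Form a *p-marked expression* by choosing an ordered list of p distinct letter positions in (1), and replacing the i-th chosen letter hx_j by h(u_ix_j). It defines a Λ-multilinear map

$$\varphi:(S^1)^p\to M$$

in u_1,…,u_p. Let L be the span of these maps. It is a Λ-module, with operators

$$(D_a\varphi)(u_1,\dots,u_p)=D_a\big(\varphi(u_1,\dots,u_p)\big)-\sum_i\varphi(\dots,D_au_i,\dots).$$

We claim L ∈ 𝒞. Since the action is finite, the elements h in marked letters can be taken from a fixed finite set. There are then only finitely many arrangements of the marked letters in the r tensor factors and in traces. Each arrangement has p + r gaps. Filling the gaps with elements of 𝒜¹ defines a C-linear map T_{p+r} → L commuting with all D_a. The images span L, proving the claim. Also 𝔭ⁿL = 0.

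For b ∈ S¹ define

$$(\rho_i(b)\varphi)(u_1,\dots,u_p)=\varphi(\dots,bu_i,\dots).$$

These operators preserve L, because h(bu_ix_j) = Σ(h_{(1)}b)(h_{(2)}(u_ix_j)). They are p commuting right actions of S¹, and

$$[D_a,\rho_i(b)]=\rho_i(D_ab).$$

Let Ω consist of the operators ρ_i(b) with **b ∈ F¹**.

**Step 2: if L is Ω-Noetherian for some p, then M is strongly Noetherian.** For a stable B-submodule N ⊂ B ⊗ M put

$$\widehat N=\{\varphi\in B\otimes L:\ \varphi(a_1,\dots,a_p)\in N\text{ for all }a_i\in F^1\}.$$

This B-submodule is stable and Ω-invariant.

Let f ∈ N be homogeneous of degree d. Write it as a B-combination of expressions (1) with d letters. Let f_q be the sum over all ways to mark q letters, so f_0 = f. The Leibniz rule gives

$$f_{q+1}(a,a_1,\dots,a_q)=D_a\big(f_q(a_1,\dots,a_q)\big)-\sum_i f_q(\dots,D_aa_i+a_ia,\dots).$$

By induction, f_p ∈ N̂. Moreover,

$$f_p(1,\dots,1)=d(d-1)\cdots(d-p+1)\,f.$$

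Hence N̂ determines N in degrees at least p. The degrees below p form a finite B-module. This proves Step 2.

**Step 3: the choice of p.** Let κ be the residue field at 𝔭. The algebra S_𝔭 has finite length over Λ_𝔭. Let J be its largest nilpotent H-stable Λ_𝔭-ideal, say J^ν = 0. It contains 𝔭S_𝔭. By (T5) over κ, the quotient S_𝔭/J is unital or zero. So there is e ∈ S_𝔭 with

$$(1-e)S_{\mathfrak p}\subset J.$$

We also have τ(J) ⊂ 𝔭Λ_𝔭. Indeed, for b ∈ 𝒜 the elements τ(bⁱ) are the power sums of the roots of its characteristic polynomial, which has coefficients in C. If b is nilpotent in S_𝔭, these sums vanish in κ for all large i. By the Vandermonde determinant, all roots of the reduced polynomial are zero. Hence τ(b) ∈ 𝔭.

Substitute (1−e)u_i for every u_i in a marked expression. All marked letters now lie in J. For the result to be nonzero, each word must contain fewer than ν marked letters, and fewer than n traces can contain a mark. Fix p = ν(n + r). Then

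$$\rho_1(1-e)\cdots\rho_p(1-e)\,L_{\mathfrak p}=0.\tag{2}$$

**Step 4: L is Ω-Noetherian.** Call a C-submodule *admissible* if it is stable and invariant under every ρ_i(S¹). Since L is a Noetherian C-module, it is enough to prove the following: every nonzero quotient Q of L by an admissible submodule contains a nonzero admissible Ω-Noetherian submodule.

Replace Q by its nonzero admissible submodule annihilated by 𝔭. Its torsion submodule over C/𝔭 is admissible, because cq = 0 implies c²D_aq = 0. That submodule is strongly Noetherian by (IH). So we may assume that Q is torsion-free, and thus Q ⊂ Q_𝔭.

Each ρ_i acts on Q_𝔭 through the finite-dimensional κ-algebra Σ = 𝒜¹ ⊗_C κ. The derivations D_a extend to Σ and preserve its maximal ideals, which are its minimal primes. A product of these ideals is zero. Passing successively to nonzero annihilator submodules, which are admissible, we may assume that each ρ_i factors through a simple quotient Σ_i of Σ.

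If 𝒜 mapped to zero in every Σ_i, the operator in (2) would be the identity on Q_𝔭 ≠ 0. So we can fix i such that the image R of F¹ in Σ_i has R_+ ≠ 0.

Since Σ_i = κR, the algebra R is an affine prime PI algebra, and its ring of central fractions embeds in Σ_i. Let Z be the algebra generated by the reduced traces of R. It lies in the centre of Σ_i.

Derivations commute with reduced traces. Thus Z is an affine D-algebra with Z_0 = k. Also Z_+ ≠ 0: otherwise (T3) would make R finite-dimensional, and R_+ would be a nonzero nilpotent ideal. By (T3),

$$\mathfrak c=\{z\in Z_+: zZ\subset R\}$$

is a nonzero ideal of Z. It is stable by the Leibniz rule.

Let Z act on Q_𝔭 through ρ_i, and put Q′ = 𝔠Q ⊂ Q. This is a nonzero admissible submodule and a D-module over Z. Nonzero elements of 𝔠 act invertibly on Q_𝔭. Therefore each Q′/𝔠^jQ′ belongs to 𝒞 and vanishes at 𝔭, so it is strongly Noetherian by (IH).

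Lemma 3.2 shows that Q′ is 𝔠-Noetherian. Since 𝔠 ⊂ R, its elements act by operators in Ω. Hence Q′ is Ω-Noetherian. This proves Step 4, and Step 2 finishes the proof. ∎

## 4. The failure of representability

Let H be finite-dimensional and nonsemisimple. By Maschke's theorem for Hopf algebras, the trivial module is not projective. Hence there is a nonsplit sequence of H-modules

$$0\to U'\to U\to k\to0$$

with U′ simple. Choose u ∈ U lifting 1. Since U is not semisimple, there is h in the Jacobson radical of H with v = hu ≠ 0. Note that h kills U′ and k.

**The algebra.** Let 𝒯 be the algebra of upper triangular matrices indexed by 0, 1, 2, 3, with entries

$$\mathcal T_{ij}=k[t_i,\dots,t_j]\otimes U^{\otimes(j-i)}.$$

Entries are multiplied by multiplying polynomials and concatenating tensors. With H acting trivially on the t_i, this is an H-algebra. Every product of four commutators vanishes in it.

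Let 𝒩 consist of the polynomials (t_2 − t_1)Q(t_0,t_1,t_2,t_3) such that

$$\int_{t_0}^{t_3}Q(t_0,t,t,t_3)\,dt=0.$$

Integration is formal. Since 𝒩 is a k[t_0,t_3]-module, 𝒩 ⊗ U^{⊗3} ⊂ 𝒯_{03} is an H-stable ideal of 𝒯.

Let ξ ∈ 𝒯 have entries ξ_{ii} = t_i and ξ_{i,i+1} = (t_{i+1} − t_i)u, with all others zero. Let W_0 be the H-subalgebra generated by ξ. Define W to be its image modulo 𝒩 ⊗ U^{⊗3}.

For every w ∈ W_0 there is a ∈ k[t] such that

$$w_{ii}=a(t_i),\qquad w_{i,i+1}\equiv\big(a(t_{i+1})-a(t_i)\big)u\pmod{k[t_i,t_{i+1}]\otimes U'}.$$

Indeed, this condition holds for ξ and is preserved by sums, products and the H-action. Consequently hw has zero diagonal, and its superdiagonal entries are (a(t_{i+1}) − a(t_i))v.

**Its identities.** Define a linear map P ↦ ⟨P⟩ from k[s_0,s_1,s_2,s_3] to H-polynomials in one variable by

$$\langle s_0^{i}s_1^{j}s_2^{l}s_3^{m}\rangle=x^i(hx)x^j(hx)x^l(hx)x^m.$$

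Put ω = (s − s_0)(s_3 − s) and

$$I(P)=\int_{s_0}^{s_3}P(s_0,s,s,s_3)\,\omega\,ds.$$

**Lemma 4.1.** *⟨P⟩ is an identity of W if and only if I(P) = 0.*

*Proof.* For w and a as above, the only possibly nonzero entry of ⟨P⟩(w) is the corner

$$P\big(a(t_0),\dots,a(t_3)\big)\prod_{i=0}^2\big(a(t_{i+1})-a(t_i)\big)\,v^{\otimes3}.$$

Divide its polynomial coefficient by t_2 − t_1 and set t_1 = t_2 = t. The middle factor becomes a′(t). By the change of variables s = a(t), the integral defining 𝒩 equals I(P)(a(t_0), a(t_3)). This proves sufficiency. Taking w = ξ proves necessity. ∎

In particular, none of the polynomials

$$g_n=\langle(s_3-s_0)^{2n}\rangle=(\operatorname{ad}x)^{2n}\big((hx)^3\big)$$

is an identity of W, since I((s_3 − s_0)^{2n}) = (s_3 − s_0)^{2n+3}/6.

**Lemma 4.2.** *Let B be an algebra over a commutative k-algebra Λ, with a Λ-linear H-action, and suppose B satisfies Id(W). If b ∈ B is a root of a monic polynomial χ ∈ Λ[s] of degree n, then g_n(b) = 0.*

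*Proof.* The Λ-linear map P ↦ ⟨P⟩(b) kills every multiple of χ(s_1). By Lemma 4.1, it also kills the kernel of I extended to Λ.

The expression q(s) = ω^{-1}(d/ds)ⁿω^{n+1} is a polynomial in s, s_0, s_3. Integration by parts gives

$$I\big(\chi(s_1)q(s_1)\big)=(-1)^n n!\int_{s_0}^{s_3}\omega^{n+1}ds=c\,(s_3-s_0)^{2n+3}$$

with c a nonzero rational number. Thus χ(s_1)q(s_1) − 6c(s_3 − s_0)^{2n} lies in the kernel of I. It follows that g_n(b) = 0. ∎

*Proof of Theorem B.* Let A be an H-module superalgebra, finite-dimensional over K ⊃ k. Its Grassmann envelope is B = A_0 ⊗ G_0 ⊕ A_1 ⊗ G_1, where G is the Grassmann algebra.

Every element of B is integral over Λ = K ⊗ G_0 of a fixed degree. To see this, write b = b_0 + b_1 according to the displayed decomposition. By Cayley–Hamilton, b_0 is a root of a monic χ of degree dim A_0 + 1. The element b_1 has at most dim A_1 odd Grassmann coefficients, and every term of χ(b) − χ(b_0) contains one of them. Hence χ(b)^{dim A_1+1} = 0.

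If B satisfies Id(W), Lemma 4.2 shows that it satisfies some g_n. Since W satisfies no g_n, we have Id(B) ≠ Id(W). Together with [Ka], this proves the theorem. ∎

## 5. Integrality of the exponent

The *index* of a nonnilpotent H-algebra is the supremum of the integers γ with the following property: for every μ, some multilinear non-identity alternates in μ disjoint sets of γ variables.

Let R be an affine PI H-algebra with finite action. By Lemma 2.1, R is a subquotient of an algebra of some finite rank ρ. Every polynomial alternating in more than ρ variables is therefore an identity of R. In particular, its index is finite.

### 5.1. A finite-dimensional algebra with the same index

**Lemma 5.1.** *If R as above has index γ ≥ 1, there is an H-algebra A, finite-dimensional over an algebraically closed extension of k, that satisfies Id(R) and has index γ.*

*Proof.* Call alternating sets of size γ *small* and those of size γ + 1 *big*. Let s be maximal such that there are non-identities with s big sets and arbitrarily many small sets. Choose μ_0 so that every polynomial with s + 1 big sets and μ_0 small sets is an identity.

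Let X consist of s big sets and μ_0 + 2 small sets of variables. Call two of the small sets z and z′. Let Y consist of ρ further variables. Let U be the relatively free algebra of R on X ∪ Y. Let S ⊂ U consist of the elements multilinear in X and alternating in its prescribed sets.

For every μ, the space S contains a nonzero value of a multilinear polynomial with at least μ small sets. Indeed, take a non-identity with s big sets and sufficiently many small sets, and identify some of its variables with X. The symmetric group on the remaining variables produces only diagrams with at most ρ rows. By Schur–Weyl duality, these variables can be specialized in kY with nonzero result.

*Commuting operators.* For b ∈ F(Y), define δ_j(b) on S by

$$f\big((1+\theta b)z_1,\dots,(1+\theta b)z_\gamma,\dots\big)=\sum_{j=0}^\gamma\theta^j\delta_j(b)f.$$

Alternating f ∈ S in any γ + 1 variables from z ∪ z′ gives zero. By Pieri's rule, a nonzero f therefore generates the S_{2γ}-module of shape (2^γ). In that module, a vector alternating in z and z′ is fixed by exchanging z and z′. Thus δ_j(b) can be computed on either set. Substitutions in different sets commute, so all the δ_j(b) commute.

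*The Razmyslov–Zubrilin identity.* Suppose g is multilinear and alternating in X as above, and linear in an extra variable w. Then

$$\sum_{j=0}^\gamma(-1)^j\delta_j(b)\,g(z,b^{\gamma-j}w)=0\tag{3}$$

is an identity. To prove this, alternate g(z, b^{γ−j}w) in z_1,…,z_γ and z_{γ+1} = w. The result is an identity by the choice of μ_0. Apply (−1)^jδ_j(b) and sum over j.

Write b_i for the substitution z_i ↦ bz_i. A term with z_i in the last slot receives the operator ∏_{l≤γ}(b_i − b_l). This is zero unless i = γ + 1. The remaining terms give γ! times (3).

*The algebra.* By (T1), the subalgebra of U generated by HY is spanned by products of boundedly many powers of elements b from a finite set. Adjoin commuting scalars λ_{b,j}, 1 ≤ j ≤ γ. Let U′ be the quotient of k[λ] ⊗ U by the H-stable ideal generated by:

- all monomials in which a variable of X occurs twice;
- all elements b^{γ+1} + Σ_{j=1}^γ (−1)^j λ_{b,j} b^{γ+1−j}.

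Then U′ is a finite k[λ]-module satisfying Id(R).

Define a map k[λ] ⊗ U → S by taking the component multilinear in X, alternating it, and letting λ_{b,j} act as δ_j(b). By (3) with w = b, this map kills the defining ideal of U′. On S it is multiplication by a nonzero integer. Hence S embeds in U′, and U′ has index γ.

By primary decomposition, U′ embeds in a finite product of algebras U′_𝔮/𝔮^N U′_𝔮, with 𝔮 prime in k[λ]. Each is finite-dimensional over a coefficient field containing k, by Cohen's theorem. One of them has index γ. Extend its scalars to an algebraic closure. ∎

### 5.2. H-simple algebras are semistable

The next proof uses semistability with respect to a character, in the style of King [Ki].

**Lemma 5.2.** *Let B be H-simple of finite dimension d over an algebraically closed field K. For some ℓ ≥ 1, the function*

$$\prod_{\nu=1}^{\ell}\det(y_1^\nu,\dots,y_d^\nu),\qquad y_i^\nu\in B,$$

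*is a linear combination of multilinear products of traces of operators on B. Each operator is a word in elements of H and in left and right multiplications by H-monomials in the y_i^ν.*

*Proof.* Regard the multiplication of B, together with finitely many operators spanning the action of H, as a point v in a representation 𝕍 of GL(B). Choose 0 ≠ ω ∈ ⋀^d B. We claim that the orbit closure of (v, ω) does not meet 𝕍 × {0}.

Suppose it does. The Hilbert–Mumford theorem [Kf] gives a one-parameter subgroup along which v has a limit and ω tends to zero. Let B = ⊕B_w be its weight decomposition and put B^w = ⊕_{i≥w}B_i. The limit conditions say

$$HB^w\subset B^w,\qquad B^wB^{w'}\subset B^{w+w'},\qquad \sum_w w\dim B_w>0.\tag{4}$$

The right ideals U^j = B^jB are H-stable. By (T6), their successive quotients are projective. Thus there are orthogonal idempotents e_j, summing to 1, with

$$U^j=\bigoplus_{i\ge j}e_iB.$$

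Again by (T6), there are t ≥ 1 and rational numbers r_j such that (e_jB)^{⊕t} is free of rank tr_j. Therefore

$$\dim e_iBe_j=\dim\operatorname{Hom}_B(e_jB,e_iB)=r_ir_jd.$$

Since B^wU^j ⊂ U^{w+j}, we have B^w ⊂ ⊕_{i−j≥w} e_iBe_j. Comparing these two filtrations gives

$$\sum_w w\dim B_w\le\sum_{i,j}(i-j)r_ir_jd=0.$$

This contradicts (4) and proves the claim.

Some invariant polynomial therefore vanishes on 𝕍 × {0} but not at (v, ω). Take a component of degree ℓ > 0 in the last coordinate that is nonzero at (v, ω). Polarize in that coordinate and substitute the vectors y_1^ν ∧ ⋯ ∧ y_d^ν. We obtain a GL(B)-invariant whose value at v is a nonzero multiple of the required product of determinants.

By the first fundamental theorem of invariant theory, it is a linear combination of complete contractions of the multiplication tensor, the operators from H, and the vectors y_i^ν. Each of these tensors has exactly one output. Hence each connected component of a contraction is a single cycle with trees attached. The trees are H-polynomials in the y_i^ν, and the cycle is a trace of the stated form. ∎

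**Lemma 5.3.** *Let A be finite-dimensional over an algebraically closed field K, with index γ ≥ 1. There are a quotient H-algebra Ā of dimension d ≥ γ, an element 0 ≠ w ∈ A, and positive integers ℓ, c with the following property. For every positive multiple μ of ℓ and every j ≥ c, the map*

$$(y_i^\nu)\longmapsto\prod_{\nu=1}^{\mu}\det\nolimits_{\bar A}(\bar y_1^\nu,\dots,\bar y_d^\nu)\;w\tag{5}$$

*is a K-linear combination of maps obtained from elements of P_{μd+j} by fixing their last j arguments in A.*

*Proof.* Let J be the largest nilpotent H-stable ideal of A. By (T5), A/J is a product of H-simple algebras B_i. The powers of the preimage of B_i stabilize at an H-stable ideal I_i. It satisfies I_i² = I_i and maps onto B_i.

Choose a basis of A consisting of a basis of J and lifts, in the I_i, of bases of the B_i. Take a nonzero basis evaluation of a polynomial with sufficiently many alternating γ-sets. Some set receives no element of J. So the components used in the evaluation, say B_1,…,B_r, have total dimension d ≥ γ. Put Ā = B_1 × ⋯ × B_r.

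There is thus a nonzero product of ideals from J, I_1,…,I_r in which every I_i occurs. Choose one with the greatest number of factors J. Replace one occurrence of each I_i by I_iI_iI_i. Replacing any of these middle factors by J gives zero, by maximality.

Let e_i ∈ I_i lift the identity of B_i. Then I_i ⊂ I_ie_i + J. After renumbering, we obtain a_0,…,a_r ∈ A such that

$$w=a_0e_1a_1\cdots e_ra_r\ne0,$$

and such that a_0v_1a_1⋯v_ra_r, for v_i ∈ I_i, depends only on the v_i modulo J.

By Burnside's theorem, every linear operator on B_i is a sum of maps y ↦ a(hy)b. Hence Δ(z) = det(z)·1 is a multilinear H-polynomial with constants on B_i. Now use Razmyslov's identity

$$\sum_l\Delta(z_1,\dots,Tz_l,\dots)=\operatorname{tr}(T)\,\Delta(z).$$

Apply it repeatedly and then set z equal to a basis. This expresses any product of traces from Lemma 5.2, times 1, as a polynomial with a bounded number of constants in each monomial. The bound does not depend on the number of traces.

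Let ℓ be a common multiple of the integers in Lemma 5.2 for the B_i. For ℓ | μ, we obtain polynomials φ_i representing a product of μ determinants on B_i, times 1. The number of constants per monomial is bounded independently of μ. Lift the constants to A and form

$$a_0e_1\varphi_1a_1\cdots e_r\varphi_ra_r.$$

Its value is w times the product of all these determinants, evaluated on the projections to the B_i. For each ν, alternate over the union of the ν-th sets of variables. Laplace expansion gives a nonzero multiple of (5).

Finally, insert extra factors e_1 beside the first e_1 so that each monomial contains exactly j constants. This does not change its value. ∎

### 5.3. Proof of Theorem C

Let R be the affine H₂-algebra associated with W in Lemma 2.2. It is nonnilpotent. Let γ ≥ 1 be its index as an H₂-algebra.

**Upper bound.** Lemma 2.2(3) gives c_n^H(W) ≤ c_n^{H₂}(R). Every diagram in the H₂-cocharacter of R has at most ρ rows, and its row γ + 1 has bounded length. The corresponding Specht module has dimension at most n^{O(1)}γⁿ.

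By Schur–Weyl duality, the sum of the multiplicities is at most the dimension of the degree n part of the relatively free algebra of R on ρ generators. This is polynomially bounded by (T1). Hence

$$c_n^H(W)\le n^{O(1)}\gamma^n.$$

**Lower bound.** Apply Lemmas 5.1 and 5.3 with H₂ in place of H. We obtain a superalgebra A satisfying the H₂-identities of R, and a quotient Ā of graded dimension (α|β), with d = α + β ≥ γ.

In each set of variables in (5), restrict α variables to even elements and β variables to odd elements. The result is w times a product of μ determinants on Ā_0 and μ determinants on Ā_1. Under S_{μα} × S_{μβ} it generates

$$S^{(\mu^\alpha)}\otimes S^{(\mu^\beta)}.$$

Decompose the constants in Lemma 5.3 into even and odd parts. On homogeneous arguments, an H₂-polynomial is an H-polynomial. For fixed parities and constants, sign-rule evaluation on A kills P_n ∩ Id(W). It is equivariant for S_{μα} × S_{μβ} after twisting by the sign of the second factor.

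Consequently, for every n ≥ μd + c, the restriction of K ⊗ P_n/(P_n ∩ Id(W)) to this subgroup contains

$$S^{(\mu^\alpha)}\otimes S^{(\beta^\mu)}.$$

By the branching rule, some diagram λ in the cocharacter of W contains both rectangles. It therefore contains their union η. For large μ, the diagram η has μd − αβ boxes, and the hook formula gives

$$\dim S^\lambda\ge\dim S^\eta\ge\mu^{-O(1)}\frac{(\mu d)!}{(\mu!)^d}\ge\mu^{-O(1)}d^{\mu d}.$$

Take μ to be the largest multiple of ℓ with μd + c ≤ n. Then n − μd is bounded, so c_n^H(W) ≥ n^{-O(1)}dⁿ. Since d ≥ γ, the upper bound forces d = γ. This proves Theorem C. ∎
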